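# Countable suprema do not generate the noncommutative measurable operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every separable C\*-algebra $A$ that is not of type I, we prove that the monotone, strong and weak sequential closures of $A$ in $A^{**}$ are all different. We also prove that the weak sequential closure omits some Borel elements satisfying the barycentric formula. This solves a problem that goes back to Pedersen's work of 1969. In particular, Abbadini's generation theorem for integrability-preserving operations fails for operators.

## 1. Introduction

Abbadini [1] proved that every operation $\mathbb R^I\to\mathbb R$ preserving integrability is generated by finitary operations and bounded countable suprema. Thus countable order structure accounts for all the operations of classical integration theory. We ask whether this remains true without commutativity.

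Let $A$ be a separable C\*-algebra in its universal representation. We identify states of $A$ with normal states of $A^{**}$. Define four subspaces of $A^{**}$:

* $\mathcal B_m(A)$ is the complex span of the closure of $A_{sa}$ under limits of bounded monotone sequences.
* $\mathcal B_s(A)$ is the closure of $A$ under strong limits of sequences.
* $\mathcal B_w(A)$ is the closure of $A$ under weak limits of sequences.
* $\mathcal B_a(A)$ consists of the $b$ for which $\varphi\mapsto\varphi(b)$ is Borel on the quasi-state space and satisfies the barycentric formula: $\varphi(b)=\int\psi(b)\,d\mu(\psi)$ whenever $\mu$ is a Borel probability measure with barycentre $\varphi$.

Closures are iterated transfinitely. We have $\mathcal B_m\subseteq\mathcal B_s\subseteq\mathcal B_w\subseteq\mathcal B_a$. For $A=C([-1,1]^{\mathbb N})$, the equality $\mathcal B_m=\mathcal B_a$ is the bounded form of Abbadini's theorem. For unital $A$, the algebra $\mathcal B_m(A)$ is the free monotone $\sigma$-complete C\*-algebra over $A$ [7, 10], the counterpart of Abbadini's free Riesz spaces.

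**Previous results.** Kadison [9] introduced $\mathcal B_m$ and Davies [5] introduced $\mathcal B_w$. Pedersen [11] proved that $\mathcal B_m(A)$ is a C\*-algebra, and that $\mathcal B_m(A)=\mathcal B_w(A)$ when $A$ is of type I. Whether this equality always holds is posed in [12, 4.5.14] and [13, §5.3.1]. Bearden [3, §2] lists it as open, together with the equalities $\mathcal B_m=\mathcal B_s$ and $\mathcal B_s=\mathcal B_w$. I know of no later solution.

Monotone and strong sequential closures can differ in special representations, even for commutative algebras [6], but this does not decide the question in $A^{**}$. Talagrand [14] constructed a separable Banach space for which the analogues of $\mathcal B_w$ and $\mathcal B_a$ differ.

**Theorem.** *Let $A$ be a separable C\*-algebra that is not of type I. Then*
$$\mathcal B_m(A)\subsetneq\mathcal B_s(A)\subsetneq\mathcal B_w(A)\subsetneq\mathcal B_a(A).$$
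*Moreover, some sequence of self-adjoint contractions in $A$ converges strongly to a projection outside $\mathcal B_m(A)$, and another converges weakly to an element outside $\mathcal B_s(A)$.*

With Pedersen's theorem, it follows that any two of the three sequential closures of a separable $A$ coincide if and only if $A$ is of type I.

An *operation* assigns a bounded operator to each tuple of bounded self-adjoint operators on a Hilbert space. It is *elementary* if it is built from the variables and $1$ by \*-algebra operations and continuous functional calculus. It is *order-generated* if we also allow pointwise limits of pointwise bounded monotone sequences, iterated arbitrarily.

**Corollary A.** *There is an operation $\Gamma$ with $0\le\Gamma(a,b,c)\le|c|$ that is a pointwise strong limit of a sequence of elementary operations but is not order-generated.*

The bound shows that $\Gamma$ preserves $p$-integrability in every semifinite von Neumann algebra.

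**Corollary B.** *For $A$ as in the Theorem, $\mathcal B_m(A)$ is not \*-isomorphic to any strongly sequentially closed C\*-algebra of operators.*

The central projections of $A^{**}$ lying in $\mathcal B_m$, $\mathcal B_s$ and $\mathcal B_w$ define $\sigma$-algebras $\mathcal D_m$, $\mathcal D_s$ and $\mathcal D_w$ on the spectrum $\widehat A$. The last is Davies's Borel structure. Mackey's Borel structure $\mathcal M$ consists of the sets whose preimage in the pure state space is Borel.

**Corollary C.** *For $A$ as in the Theorem, $\mathcal D_m\subsetneq\mathcal D_s\subsetneq\mathcal D_w\subsetneq\mathcal M$.*

**Method.** We build a sequence $(x_n)$ in a UHF algebra, governed by paths of labels. A label is admitted only if averages of past increments nearly annihilate it, and this forces convergence. Along generic paths the limit is $0$.

We then construct a state that looks generic to a given element of the smaller class, although $x_n\to1$ in that state. Following generic paths sends $x_n$ to $0$, but a suitable mixture of such paths fluctuates very little. Noncommutativity lets us rewrite that mixture in another basis, in which an admissible label restores the value $1$.

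The use of rare generic events is inspired by Blackwell [4] and Talagrand [14]. Section 4 uses Hechler's topology and a version of the Baumgartner–Dordal rank argument [2].

## 2. Two general lemmas

Let $F$ be a separable unital C\*-algebra. Call $b\in F^{**}$ *Borel* if $\varphi\mapsto\varphi(b)$ is Borel on the state space of $F$. A *null sequence* is a sequence $(g_m)$ of self-adjoint Borel elements with $\varphi(g_m)\to0$ for every state $\varphi$ of $F$. We treat three cases in parallel.

| Case | Class $\mathcal B$ | Allowed null sequences |
|---|---|---|
| I | $\mathcal B_m$ | decreasing |
| II | $\mathcal B_s$ | positive |
| III | $\mathcal B_w$ | all |

A state $\Psi$ of $F^{**}$, not necessarily normal, *respects* $(g_m)$ if $\liminf_m|\Psi(g_m)|=0$. Let $\Psi^\circ$ be the normal state that agrees with $\Psi$ on $F$.

**Lemma 1.** *For each $b\in\mathcal B(F)$ there are countably many allowed null sequences such that $\Psi(b)=\Psi^\circ(b)$ for every $\Psi$ respecting them all.*

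*Proof.* The property holds on $F$ and is preserved by linear combinations. Suppose that $b_m\in\mathcal B(F)$ have it and that $b_m\to b$ in the relevant sense. Collect the families for all the $b_m$, and add:

* in Case I, the sequence $|b-b_m|$;
* in Case II, the sequence $(b-b_m)^*(b-b_m)$;
* in Case III, the real and imaginary parts of $b-b_m$.

If $\Psi$ respects all these, then $\Psi(b-b_m)=\Psi(b)-\Psi^\circ(b_m)$ converges to $\Psi(b)-\Psi^\circ(b)$. The added sequences force this limit to be $0$, using Cauchy–Schwarz in Case II. ∎

Write $b_{j,n}\rightsquigarrow b$ if the family $(b_{j,n})$ is bounded and
$$\lim_j\limsup_n|\varphi(b_{j,n}-b)|=0\quad\text{for every state }\varphi .$$
This is weak convergence along a filter on $\mathbb N^2$.

**Lemma 2.** *If $b_{j,n}\in\mathcal B_a(A)$ are self-adjoint and $b_{j,n}\rightsquigarrow b$, then $b\in\mathcal B_a(A)$.*

*Proof.* The function $\varphi(b)=\lim_j\limsup_n\varphi(b_{j,n})$ is Borel. Fatou's lemma and dominated convergence give $\lim_j\limsup_n\int|\psi(b_{j,n}-b)|\,d\mu(\psi)=0$. So the barycentric formula passes to $b$. ∎

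## 3. The algebra and the element

Fix one of the three cases. Fix finite sets $0\in K_1\subseteq K_2\subseteq\cdots$ whose union is the set of complex algebraic numbers. We recursively define finite sets $\Lambda_n$, the spaces and algebras
$$H_n=\ell^2(\Lambda_1)\otimes\dots\otimes\ell^2(\Lambda_n),\qquad F_n=B(H_n),$$
and elements $x_n,y_n\in F_n$. The embeddings are $a\mapsto a\otimes1$. Start with $F_0=\mathbb C$, $x_0=1$ and $y_0=0$.

Put $\Delta(m,n)=(x_m-x_n)^2+(y_m-y_n)^2$. A *test operator* of *length* $L$ and *horizon* $n_L$ is an operator
$$Z=\frac1L\sum_{l=1}^L\Delta(n_{l-1},n_l),\qquad 0\le n_0\le\dots\le n_L .$$
Its *truncation at $k$* is obtained by replacing each $n_l$ by $\min(n_l,k)$.

A *label at time $n$* is a pair $(c,j)$ as follows. The element $c\in F_{n-1}$ is a self-adjoint contraction with matrix entries in $K_n$, the index $j$ lies in $\{1,\dots,n,\infty\}$, and
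$$\|ZcZ'\|\le2000\,L^{-1/8}\tag{1}$$
for all $L\ge1$ and all test operators $Z,Z'$ with lengths at least $L$ and horizons at most $\min(j,n-1)$. We also require that

* $c$ is a projection in Cases I and III;
* $j=\infty$ in Cases I and II.

The pair $(0,\infty)$ is always a label, called the *reset*.

Let $\Lambda_n$ consist of the labels at time $n$ and one further symbol $*$, called *idle*. With $e_\lambda$ the coordinate projections of $\ell^2(\Lambda_n)$, put
$$x_n=x_{n-1}\otimes e_*+\sum_{(c,j)}c\otimes e_{(c,j)},\qquad y_n=y_{n-1}\otimes e_*+\sum_{(c,j)}2^{-j}1\otimes e_{(c,j)} .$$
Let $F=\overline{\bigcup_nF_n}$, a UHF algebra.

Each $x_n$ is a self-adjoint contraction, and it is a projection in Cases I and III. Each $y_n$ is diagonal and commutes with $x_n$. In Cases I and II, $y_n=0$. Hence in all cases $0\le\Delta(m,n)\le4$ and $0\le Z\le4$.

Let $p_{j,n}$ be the spectral projection of $y_n$ for $[0,2^{-j}]$, and put $x_{j,n}=x_np_{j,n}$. In Cases I and II this is just $x_n$.

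**Proposition 3.** *There is a self-adjoint contraction $x\in\mathcal B_a(F)$ with $x_{j,n}\rightsquigarrow x$. In Case II, $x_n\to x$ weakly. In Case I, $x_n\to x$ strongly and $x$ is a projection.*

*Proof.* We first show that
$$\|Zx_{j,n}Z'\|\le2032\,L^{-1/8}\tag{2}$$
whenever $Z,Z'$ have lengths at least $L$ and horizons at most $\min(j,n)$.

Decompose $H_n$ according to the time and label of the last non-idle coordinate. Let $Q$ be the projection onto the block with time $k$ and label $(c,j')$. It commutes with $F_{k-1}$. For $k\le m\le n$ we have $x_mQ=cQ$ and $y_mQ=2^{-j'}Q$. Thus $Q$ commutes with $Z$, $Z'$ and $x_{j,n}$.

If $j'<j$, then $x_{j,n}Q=0$. Otherwise $x_{j,n}Q=cQ$, and (1) applies to the truncations of $Z$ and $Z'$ at $k-1$. On this block, truncation changes at most one summand of each test operator, and so changes the operator by at most $4/L$. The total error is at most $32/L$. On the remaining, entirely idle, block $Z$ vanishes. This proves (2).

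Now work in the universal representation. Let $W$ be the closed span of all weak limits of sequences $(Z_k\eta)$, where $\eta$ is a vector and the $Z_k$ are test operators with lengths tending to infinity.

Let $w$ be a weak cluster point of $(x_{j,n})$ along the filter defining $\rightsquigarrow$. The bound (2) passes to $w$, with no restriction on horizons. Taking two successive weak limits gives
$$\langle w\zeta,\zeta'\rangle=0\qquad(\zeta,\zeta'\in W).\tag{3}$$

If $\zeta\perp W$, then $(x_n\zeta)$ and $(y_n\zeta)$ converge in norm. Otherwise there are $\varepsilon>0$ and $m_1<n_1<m_2<\cdots$ with $\langle\Delta(m_i,n_i)\zeta,\zeta\rangle\ge\varepsilon$. These give test operators $Z_k$ of length $2k$ with $\langle Z_k\zeta,\zeta\rangle\ge\varepsilon/2$. A weak subsequential limit of $(Z_k\zeta)$ then contradicts $\zeta\perp W$.

In Cases I and II, $w\zeta=\lim x_n\zeta$ for $\zeta\perp W$. Together with (3), this determines the self-adjoint operator $w$. So $x_n$ converges weakly. In Case I we also have $\|x_n\zeta\|^2=\langle x_n\zeta,\zeta\rangle\to0$ for $\zeta\in W$, so the convergence is strong.

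In Case III, $w\ge0$, so (3) gives $wW=0$. Let $\zeta\perp W$. As diagonal operators, $|p_{j,m}-p_{j,n}|\le2^j|y_m-y_n|$. Hence $\lim_n\langle x_n\zeta,p_{j,n}\zeta\rangle$ exists for each $j$. These limits are nonnegative and decrease with $j$, so they determine $\langle w\zeta,\zeta\rangle$. Again $w$ is unique.

In each case $x=w$ lies in $\mathcal B_a(F)$ by Lemma 2. ∎

## 4. Generic paths

A *path* is an element of $\Omega=\prod_n\Lambda_n$. Its *events* are the pairs $(t,\omega_t)$ with $\omega_t\ne*$. A *stem* is a path $s$ with finitely many events, and $|s|$ is the time of its last event. The stem without events is $\emptyset$, with $|\emptyset|=0$. A path is *after $N$* if all its events have times greater than $N$. If $\omega$ is after $|s|$, then $s\omega$ denotes the path having the events of both.

The algebra $F$, and hence $F^{**}$, acts on $\ell^2(\Omega)$. We identify paths with basis vectors, and $H_N$ with the span of the stems with $|s|\le N$. For $\omega$ after $N$, the map $s\mapsto s\omega$ extends to an isometry $\xi\mapsto\xi\omega$ on $H_N$ that intertwines $F_N$. Write $b[\zeta]=\langle b\zeta,\zeta\rangle$. If $b$ is Borel, so is the function $\omega\mapsto b[\xi\omega]$.

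We use the following rule without further comment.

* If all paths in the support of $\zeta$ are idle at time $n$, then $x_n\zeta=x_{n-1}\zeta$ and $y_n\zeta=y_{n-1}\zeta$.
* If they all have label $(c,j)$ at time $n$, then $x_n\zeta=c\zeta$ and $y_n\zeta=2^{-j}\zeta$.

Let $\mathcal P_0$ be the set of pure states of $F$ in whose GNS representation $x$ vanishes. Suppose $\omega$ has infinitely many resets. The paths eventually equal to $\omega$ span an irreducible subspace. Each of them is annihilated by all the $x_{j,n}$ for infinitely many $n$, so $x$ vanishes on this subspace. Therefore
$$b\mapsto b[\xi\omega]\ \text{ belongs to }\mathcal P_0\qquad(\xi\in H_N,\ \|\xi\|=1,\ \omega\text{ after }N).\tag{4}$$

A *promise* is a function $f$ from stems to $\mathbb N$. A path *obeys* $f$ if each of its events occurs later than $f(s)$, where $s$ is the stem formed by the preceding events. Let $\Omega_\infty$ be the set of paths with infinitely many events, and let $[f]$ be the set of those obeying $f$.

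The sets $s[f]=\{s\omega:\omega\in[f]\}$, where $f(\emptyset)\ge|s|$, are nonempty. They form a base for a topology on $\Omega_\infty$ that refines the product topology. All category notions refer to this topology. It is a Baire space, because a decreasing sequence of basic sets with strictly growing stems contains the union of those stems. The map $\omega\mapsto s\omega$, defined on paths after $|s|$, is a homeomorphism between open subsets of $\Omega_\infty$.

Let $\mathcal G$ be the family of subsets of $\Omega$ that contain a comeagre subset of some $[f]$. It is a proper filter, since $[f]\cap[f']=[\max(f,f')]$. “For *almost every* $\omega$” means “for all $\omega$ in some member of $\mathcal G$”. We will only intersect finitely many members of $\mathcal G$ at a time.

**Lemma 4.**

1. *For each $N$, almost every path is after $N$ and has infinitely many resets.*
2. *If $Y\in\mathcal G$, then for all sufficiently large $t$ and every label $\lambda$ at time $t$, we have $(t,\lambda)\omega\in Y$ for almost every $\omega$.*
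3. *Let $Y_1,Y_2,\dots$ be Borel sets whose union meets every member of $\mathcal G$. For every promise $f$ there are an index $n$ and a stem $u$, obeying $f$ and ending with a reset, such that $u\omega\in Y_n$ for almost every $\omega$.*

*Proof.* (1) Use the constant promise $N$. Having at least $k$ resets is an open dense condition.

(2) Let $Y$ be comeagre in $[f]$ and let $t>f(\emptyset)$. Then $[f]$ contains a basic set $(t,\lambda)[f']$, and $Y$ is comeagre in it.

(3) The union is nonmeagre in $[f]$, since otherwise its complement would lie in $\mathcal G$. By the Baire property, some $Y_n$ is comeagre in a basic set $u[f']\subseteq[f]$. Then $u$ obeys $f$. Append a sufficiently late reset to $u$ and apply (2). ∎

Let $\mu$ be a finitely supported probability measure on stems. For an interval $I$ of integers, write $\mu\langle I\rangle$ for the probability of having an event in $I$. Call $\mu$ *spread* if its weights are rational and
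$$\sum_l\mu\langle I_l\rangle^2\le4$$
for every finite family of disjoint intervals $I_l$.

**Lemma 5.** *If every promise is obeyed by some member of a set $\mathcal S$ of stems, then $\mathcal S$ carries a spread measure.*

*Proof.* Call a stem $s$ *good* if some spread measure is carried by the stems $u$ after $|s|$ with $su\in\mathcal S$. Members of $\mathcal S$ are good, by taking $u=\emptyset$.

Suppose $s$ has good extensions $s(t,\lambda)$ with $t$ arbitrarily large. We claim that $s$ is good. Choose four such extensions $s(t_i,\lambda_i)$ successively, with witnessing measures $\mu_i$, so that $t_1<\dots<t_4$ and all events occurring in $\mu_i$ lie in $(t_i,t_{i+1})$, where $t_5=\infty$. Let $\mu$ be the average of the images of the $\mu_i$ under $u\mapsto(t_i,\lambda_i)u$. Then
$$\mu\langle I\rangle\le\tfrac14\#\{i:t_i\in I\}+\tfrac14\sum_{i:\,t_i\notin I}\mu_i\langle I\rangle .$$
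A term of the last sum is nonzero only if $\min I\in(t_i,t_{i+1})$, so at most one term is nonzero. The $\ell^2$-norm over disjoint intervals is therefore at most $1+\frac14\sqrt{4\cdot4}=2$. This proves the claim.

So for each stem $s$ that is not good, we can choose $f(s)$ such that no extension $s(t,\lambda)$ with $t>f(s)$ is good. Put $f=0$ on good stems. If $\emptyset$ were not good, then no stem obeying $f$ would be good, contrary to the hypothesis. ∎

## 5. Freezing Borel values

A *packet* is a unit vector with algebraic coordinates in some $H_N$. An *ensemble in $H_N$* is a finite list $X=((\xi_k,U_k))_k$ of packets in $H_N$ and ultrafilters $U_k\supseteq\mathcal G$ on $\Omega$. It defines a state of $F^{**}$:
$$\Psi_X(b)=\operatorname*{mean}_k\ \lim_{\omega\to U_k}b[\xi_k\omega].$$
Lemma 4(1) gives $\Psi_X(a)=\operatorname{mean}_ka[\xi_k]$ for $a\in F$. With (4), it also shows that $\Psi_X$ lies in the weak\* closed convex hull of $\mathcal P_0$ in $(F^{**})^*$. Rational convex combinations of lists are formed by repeating entries.

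For a state $\Psi$ and an interval $J$ of times, define the *variation*
$$v_J(\Psi)=\sup\Big(\sum_l\Psi\big(\Delta(n_{l-1},n_l)\big)^2\Big)^{1/4},$$
where the supremum is over all $n_0\le\dots\le n_L$ in $J$. Put $v=v_{[0,\infty)}$.

Since $\Psi(\Delta(m,n))^{1/2}$ is a pseudometric, Minkowski's inequality gives $v_{[a,c]}\le v_{[a,b]}+v_{[b,c]}$, also for $c=\infty$. The function $v_J^2$ is convex. By Cauchy–Schwarz, a test operator of length at least $L$ satisfies
$$\Psi(Z)\le v(\Psi)^2L^{-1/2}.\tag{5}$$

**Lemma 6.** *Let $X$ be an ensemble in $H_N$, let $E$ be a finite set of self-adjoint Borel elements, let $(g_m)$ be a null sequence, and let $\delta>0$. There are $N'>N$, an index $m_0$, packets $\zeta_1,\dots,\zeta_D\in H_{N'}$ and reals $a_k(h)$ for $h\in E$ such that:*

1. *Each $\zeta_k$ equals $\xi u$ for a packet $\xi$ of $X$ and a stem $u$ after $N$ that ends with a reset.*
2. *The state $\sigma=\operatorname{mean}_k(\,\cdot\,)[\zeta_k]$ agrees with $\Psi_X$ on $F_N$, and $v_{[N,\infty)}(\sigma)\le3$.*
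3. *We have $\operatorname{mean}_ka_k(h)=\Psi_X(h)$, and for each $k$ almost every $\omega$ satisfies*
$$|h[\zeta_k\omega]-a_k(h)|<\delta\quad(h\in E),\qquad|g_m[\zeta_k\omega]|<\delta\quad(m\ge m_0).$$

*Proof.* By convexity we may assume that $X$ is a single pair $(\xi,U)$. Put $a_k(h)=\Psi_X(h)$. Let $Y_n$ be the Borel set of paths $\omega$ after $N$ with
$$|h[\xi\omega]-\Psi_X(h)|<\delta\quad(h\in E),\qquad|g_m[\xi\omega]|<\delta\quad(m\ge n).$$
Since $(g_m)$ is null, $\bigcup_nY_n$ belongs to $U$, so it meets every member of $\mathcal G$.

Let $\mathcal S$ be the set of stems $u$ after $N$, ending with a reset, such that for some $n$ we have $u\omega\in Y_n$ for almost every $\omega$. By Lemmas 4(3) and 5, $\mathcal S$ carries a spread measure $\mu$. Write $\mu$ as the uniform distribution on a list $u_1,\dots,u_D$. Put $\zeta_k=\xi u_k$, and let $m_0$ be the largest of the corresponding indices $n$.

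For $N\le m\le m'$, we have $\Delta(m,m')[\zeta_k]=0$ unless $u_k$ has an event in $(m,m']$. Hence $\sigma(\Delta(m,m'))\le4\mu\langle(m,m']\rangle$, and so $v_{[N,\infty)}(\sigma)^2\le8$. ∎

By Lemma 4(2), assertion (3) persists when any one event is appended to $\zeta_k$ at a sufficiently late time.

## 6. Restoring the value 1

For $I\subseteq\{1,\dots,D\}$, let $e_I$ be the projection of $\mathbb C^D\otimes\mathbb C^d$ onto $\mathbb C^I\otimes\mathbb C^d$.

**Lemma 7.** *For each $D$ there are $d$, projections $P_1,\dots,P_R$ on $\mathbb C^D\otimes\mathbb C^d$ with sum $1$, and self-adjoint contractions $c_r$ with $c_rP_r=P_r$, all with algebraic entries, such that*
$$\|e_Ic_re_J\|\le5\sqrt{(|I|+|J|)/D}\qquad\text{for all }I,J,r.\tag{6}$$
*They can be chosen of either of two kinds:*

* Fourier: *each $c_r=P_r$ has rank one;*
* signed: *$R=2$ and $c_1=-c_2=P_1-P_2$.*

*Proof.* For the first kind, take $d=1$ and the projections onto the Fourier basis. Then $\|e_IP_re_J\|=\sqrt{|I||J|}/D$.

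For the second kind, let $G$ be a Haar random unitary on $\mathbb C^D\otimes\mathbb C^{d'}$, and put $n=Dd'$. For unit vectors $\xi,\eta$,
$$\Pr\big(|\langle G\xi,\eta\rangle|^2\ge t\big)\le e^{-(n-1)t}.$$
Fix nonempty $I,J$ and put $\alpha=(|I|+|J|)/D$. The unit spheres of the ranges of $e_I$ and $e_J$ have $\frac14$-nets giving at most $9^{2\alpha n}$ pairs. The norm $\|e_IGe_J\|$ is at most twice the largest matrix coefficient over these pairs. Hence
$$\Pr\big(\|e_IGe_J\|\ge2\sqrt{5\alpha}\big)\le\exp\big(\alpha(2n\log9-5(n-1))\big),$$
which tends to $0$ as $d'\to\infty$.

There are finitely many pairs $I,J$, and $2\sqrt5<5$. Unitaries with entries in $\mathbb Q(i)$ are dense, by the Cayley transform. So some such unitary $G$ satisfies (6). Take $d=2d'$ and $c_1=\begin{pmatrix}0&G\\G^*&0\end{pmatrix}$. ∎

Put $\varepsilon_0=0$. For $j\ge1$, put $\varepsilon_j=0$ in Cases I and II, and $\varepsilon_j=2^{-j}$ in Case III. An ensemble in $H_N$ is *$j$-alive* if all its packets satisfy $x_N\xi=\xi$ and $y_N\xi=\varepsilon_j\xi$. The same equations then hold at all later times.

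**Proposition 8.** *Let $X$ be an ensemble in $H_N$ with $v(\Psi_X)\le2$, and let $1\le j\le N$. Let $E$ be a finite set of self-adjoint Borel elements, let $(g_m)$ be an allowed null sequence, and let $\delta>0$. There are $N^+>N$ and a $j$-alive ensemble $Y$ in $H_{N^+}$ such that:*

1. *$\Psi_Y=\Psi_X$ on $F_N$, and $v_{[N,\infty)}(\Psi_Y)\le8$;*
2. *$|\Psi_Y(h)-\Psi_X(h)|\le2\delta$ for $h\in E$;*
3. *$|\Psi_Y(g_m)|\le2\delta$ for all sufficiently large $m$.*

*Proof.* **Step 1: a change of basis.** Apply Lemma 6. The resulting state satisfies $v(\sigma)\le5$. Apply Lemma 7 to the resulting $D$, using the signed kind in Case II and the Fourier kind otherwise.

Choose distinct times $t_{k,i}>N'$ for $k\le D$ and $i\le d$. Let $\theta_{k,i}$ be $\zeta_k$ followed by a reset at time $t_{k,i}$. Take the times late enough to preserve Lemma 6(3), and let $N''$ be the largest of them.

The $\theta_{k,i}$ are orthonormal. Identify their span $V$ with $\mathbb C^D\otimes\mathbb C^d$. Because the reset times differ, the compression of any $a\in F_{N'}$ to $V$ is diagonal, with entries $a[\zeta_k]$. Also, $x_m$ and $y_m$ vanish on $V$ for $m\ge N'$.

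By Gram–Schmidt, choose an orthonormal basis $\mathcal O_r$ of the range of $P_r$ consisting of packets. Put $\mathcal O=\bigcup_r\mathcal O_r$. Traces do not depend on the basis. So the mean state of $\mathcal O$ agrees with $\sigma$ on $F_{N'}$, and almost every $\omega$ satisfies
$$\Big|\operatorname*{mean}_{\eta\in\mathcal O}h[\eta\omega]-\Psi_X(h)\Big|<\delta\quad(h\in E),\qquad\Big|\operatorname*{mean}_{\eta\in\mathcal O}g_m[\eta\omega]\Big|<\delta\quad(m\ge m_0).\tag{7}$$

**Step 2: the label estimate.** Let $s$ be a stem after $N''$, and let $\tau>\max(N'',|s|)$. Define $c_r^s\in F_{\tau-1}$ by $\eta s\mapsto(c_r\eta)s$ for $\eta\in V$, and by $0$ on $H_{\tau-1}\ominus Vs$. Its entries lie in $K_\tau$ for all large $\tau$. We claim that
$$\|Zc_r^sZ'\|\le1200\,L^{-1/8}\tag{8}$$
whenever $Z,Z'$ have lengths at least $L$ and horizons at most $N'$.

The vectors $Z(\theta_{k,i}s)$ are orthogonal, with norms $z_k=\|Z\zeta_k\|\le4$. Define $z_k'$ similarly. The left side of (8) then equals $\|zc_rz'\|$, where $z$ and $z'$ are the corresponding diagonal matrices.

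By (5), $\operatorname{mean}_kz_k^2=\sigma(Z^2)\le4\sigma(Z)\le100L^{-1/2}$. So the set $I=\{k:z_k>L^{-1/8}\}$ satisfies $|I|/D\le100L^{-1/4}$. The same bound holds for the corresponding set $J$ for $z'$. By (6), $\|e_Ic_re_J\|\le71L^{-1/8}$. Splitting $z$ and $z'$ along $I$ and $J$ gives
$$\|zc_rz'\|\le(16\cdot71+8)L^{-1/8},$$
which proves (8).

**Step 3: Cases I and II.** We choose times $N''<\tau_1<\dots<\tau_R$ and stems
$$s_0=\emptyset,\qquad s_r=s_{r-1}\big(\tau_r,(c_r^{s_{r-1}},\infty)\big).$$

We first check that $c=c_r^{s_{r-1}}$ gives a label when $\tau_r$ is large. Let $N'\le m<\tau_r$. On $Vs_{r-1}$, the operator $x_m$ is $0$ if $m<\tau_1$, and it acts as $c_q$ if $\tau_q\le m<\tau_{q+1}$. In Case I, $c_qc_r=0$ for $q<r$, so $x_m$ vanishes on the range of $c$ throughout. In Case II, $x_m$ leaves that range invariant, and its restriction to the range changes at most once.

Let $Z$ have length at least $L$ and horizon less than $\tau_r$, and let $Z^0$ be its truncation at $N'$. By the previous paragraph, all but at most two summands of $Z$ and $Z^0$ agree on the range of $c$. So $\|(Z-Z^0)c\|\le8/L$. With (8), this gives $\|ZcZ'\|\le1200L^{-1/8}+64/L$, which implies (1).

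Next we choose the times. Put
$$T_r^h(\omega)=\frac1{Dd}\sum_{\eta\in\mathcal O_r}h[\eta\omega],\qquad T_r=(T_r^h)_{h\in E\cup\{g_{m_0}\}} .$$
The function $T_r$ is bounded with values in a finite-dimensional space, which we give the supremum norm. Once $s_r$ is chosen, let $C_r$ be the set of limits of $T_r(s_r\omega)$ along ultrafilters containing $\mathcal G$. We maintain the following statement.

> $(S_r)$: for almost every $\omega$, the path $\omega'=s_r\omega$ satisfies (7), and $\operatorname{dist}(T_q(\omega'),C_q)<\delta/R$ for $1\le q\le r$.

Step 1 gives $(S_0)$. If $\tau_r$ is large, Lemma 4(2) carries all the conditions of $(S_{r-1})$ over to $s_r$. The new condition, for $q=r$, holds automatically. Otherwise the set where it fails would belong to an ultrafilter containing $\mathcal G$, and the limit along that ultrafilter would lie outside $C_r$.

Fix one path $\omega'$ as in $(S_R)$. For each $r$, choose $U_r\supseteq\mathcal G$ such that $\lim_{\omega\to U_r}T_r(s_r\omega)$ is within $\delta/R$ of $T_r(\omega')$. Let $Y$ consist of the pairs $(\eta s_r,U_r)$ with $r\le R$ and $\eta\in\mathcal O_r$. Put $N^+=\tau_R$. Since $c_rP_r=P_r$, the ensemble $Y$ is $j$-alive.

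The state $\Psi_Y$ agrees with $\sigma$ on $F_{N'}$. From time $N'$ on, each packet of $Y$ is an eigenvector of $x_m$, with eigenvalue first $0$, then possibly $-1$, and finally $1$. So $v_{[N,\infty)}(\Psi_Y)\le3+3$, which proves (1).

We have
$$\Psi_Y(h)=\sum_r\lim_{\omega\to U_r}T_r^h(s_r\omega).$$
Comparing with (7) at $\omega'$ gives (2), and also $\Psi_Y(g_{m_0})\le2\delta$. In Case I the sequence $(g_m)$ decreases to $0$, so (3) follows. In Case II, let $m\ge m_0$. Since $g_m\ge0$, the statement $(S_r)$ gives $0\le T_r^{g_m}(s_r\omega)<\delta$ for almost every $\omega$. As $R=2$, (3) follows.

**Step 4: Case III.** Fix an ultrafilter $U\supseteq\mathcal G$, and let $X'=((\eta,U))_{\eta\in\mathcal O}$, an ensemble in $H_{N''}$. By (7), $|\Psi_{X'}(h)-\Psi_X(h)|\le\delta$ for $h\in E$.

Apply Lemma 6 to $X'$. This gives packets $\eta u\in H_{N'''}$. If $\eta\in\mathcal O_r$, the projection onto $\eta u$ is $c_r^u$. Since $j\le N'$, estimate (8) shows that $(c_r^u,j)$ is a label at all late times. Append this event to $\eta u$, late enough to preserve Lemma 6(3).

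These packets, each paired with $U$, form a $j$-alive ensemble $Y$ satisfying (2) and (3). Its state agrees with $\Psi_X$ on $F_N$. Its variations on $[N,N']$, $[N',N'']$, $[N'',N''']$ and $[N''',\infty)$ are at most $3$, $0$, $3$ and $\sqrt2$ respectively. This gives (1). ∎

## 7. The separating state

**Proposition 9.** *Given countably many allowed null sequences, there is a state $\Psi$ in the weak\* closed convex hull of $\mathcal P_0$ that respects them all and satisfies $\Psi^\circ(x)=1$.*

*Proof.* List the sequences as $g^1,g^2,\dots$, each occurring infinitely often. We construct $1=N_0<N_1<\cdots$, $j$-alive ensembles $X_j$ in $H_{N_j}$ with states $\Psi_j$, and elements $h_j=g^j_{m_j}$ with $m_j\ge j$. For $j\ge1$ they will satisfy:

* (a) $\Psi_j=\Psi_{j-1}$ on $F_{N_{j-1}}$, and $v_{[N_{j-1},\infty)}(\Psi_j)\le2^{1-j}$;
* (b) $|\Psi_j(h_j)|\le2^{-j}$, and $|\Psi_j(h_i)-\Psi_{j-1}(h_i)|\le2^{-j}$ for $i<j$;
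* (c) $\Psi_j(x_{k,m})\ge1-2^{1-j}$ for $m\ge N_{j-1}$ and $1\le k<j$.

Let $X_0$ have the single packet $\emptyset$, so that $v(\Psi_0)=0$. Condition (a) then keeps $v(\Psi_j)\le2$ at every stage.

At stage $j$, fix $M\ge2^j$ with $64\sqrt{2/M}\le4^{-j}$, and put $t_0=N_{j-1}$. For $i=1,\dots,M$ in turn, apply Proposition 8 to the *same* ensemble $X_{j-1}$, with
$$N=t_{i-1},\qquad E=\{h_1,\dots,h_{j-1}\},\qquad g=g^j,\qquad\delta=2^{-j-1}.$$
Call the result $Y_i$, and put $t_i=N^+$. Let $X_j$ be the average of $Y_1,\dots,Y_M$, and put $N_j=t_M$. For large $m_j$, (b) holds. The first half of (a) is clear.

Suppose $m\ge t_0$ lies outside the window $(t_{i-1},t_i)$. In the state $\Psi_{Y_i}$, the operator $x_m$ then has the definite value $1$. The operator $y_m$ has the definite value $\varepsilon_{j-1}$ before the window and $\varepsilon_j$ after it. The windows are disjoint, so $\Psi_j(x_{k,m})\ge1-2/M$ for all $m\ge t_0$ and $1\le k<j$. This gives (c).

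For the variation, take $t_0\le n_0\le\dots\le n_L$ and put $d_{i,l}=\Psi_{Y_i}(\Delta(n_{l-1},n_l))$. Call $(i,l)$ *active* if $n_{l-1}$ or $n_l$ lies in the $i$-th window. Each $l$ belongs to at most two active pairs, so
$$\sum_l\Big(\sum_{i:\,(i,l)\text{ active}}d_{i,l}\Big)^2\le2\sum_{i,l}d_{i,l}^2\le2M\cdot8^4 .$$
For an inactive pair, $d_{i,l}=0$ unless $n_{l-1}\le t_{i-1}<t_i\le n_l$. This happens for at most one $l$ for each $i$, and then $d_{i,l}=(\varepsilon_j-\varepsilon_{j-1})^2\le4^{-j}$. Therefore
$$v_{[t_0,\infty)}(\Psi_j)^2\le64\sqrt{2/M}+4^{-j}\le4^{1-j}.$$
This proves (a) and completes the construction.

Let $\Psi$ be a weak\* cluster point of $(\Psi_j)$. By (b), $|\Psi(h_j)|\le2^{1-j}$, so $\Psi$ respects every given sequence. By (a), $\Psi=\Psi_j$ on $F_{N_j}$. So (c) gives $\lim_m\Psi^\circ(x_{k,m})=1$ for every $k$, and hence $\Psi^\circ(x)=1$. ∎

**Proposition 10.** *No $b\in\mathcal B(F)$ both vanishes on $\mathcal P_0$ and satisfies $\varphi(b)\ge\varphi(x)$ for all pure states $\varphi$. In particular, $x\notin\mathcal B(F)$.*

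*Proof.* Given such a $b$, apply Proposition 9 to the sequences supplied by Lemma 1. Then $\Psi^\circ(b)=\Psi(b)=0$. By Choquet's theorem, $\Psi^\circ$ is the barycentre of a probability measure on the pure states. Since $b,x\in\mathcal B_a(F)$, we get $\Psi^\circ(b)\ge\Psi^\circ(x)=1$, a contradiction. ∎

## 8. Proofs of the main results

We use Glimm's theorem [8] in Pedersen's form [12, 6.7.3].

> If $A$ is separable and not of type I, and $F$ is a UHF algebra, there are a C\*-subalgebra $C\subseteq A$ and a closed projection $q\in A^{**}$ commuting with $C$ such that $qAq=qC\cong F$.

Since $A$ is separable and $q$ is closed, there are positive contractions $e_n\in A$ with $e_n\uparrow1-q$. In particular, $1$ and all closed projections lie in $\mathcal B_m(A)$.

**Proof of the Theorem.** Fix a case, with its algebra $F$ and element $x$. Let $\kappa:F\to qAq$ be the isomorphism above, and put $\Phi(a)=\kappa^{-1}(qaq)$ for $a\in A$. Extend both maps normally to the biduals.

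We have $\Phi(e_n)=0$, so $\Phi(1-q)=0$ and $\Phi(a)=\Phi(qaq)$ on $A^{**}$. By normality, $\Phi\kappa=\mathrm{id}$ and $\kappa\Phi(a)=qaq$. Thus $\kappa$ identifies $F^{**}$ with the corner $qA^{**}q$.

The map $\Phi$ is a normal completely positive contraction. It therefore preserves monotone and weak sequential limits, and by the Schwarz inequality it preserves strong ones. Hence $\Phi(\mathcal B(A))\subseteq\mathcal B(F)$. By Proposition 10,
$$\hat x:=\kappa(x)\notin\mathcal B(A).$$

In Cases I and II, choose self-adjoint contractions $\tilde x_n\in C$ with $q\tilde x_n=\kappa(x_n)$. Put $r_n=1-q-e_n$, which tends strongly to $0$. The self-adjoint contractions
$$(1-e_n)\tilde x_n(1-e_n)=\kappa(x_n)+r_n\tilde x_nr_n$$
belong to $A$. In Case I they converge strongly to the projection $\hat x$. In Case II they converge weakly to $\hat x$.

In Case III, $\kappa(x_{j,n})\in qAq\subseteq\mathcal B_m(A)$ and $\kappa(x_{j,n})\rightsquigarrow\hat x$. So $\hat x\in\mathcal B_a(A)$ by Lemma 2. ∎

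**Proof of Corollary A.** Let $A$ be the universal unital C\*-algebra generated by two self-adjoint contractions $a_0,b_0$. It is separable and not of type I. By the Theorem, there are noncommutative polynomials $p_n$ such that $p_n(a_0,b_0)$ converges strongly to a projection $\hat x\notin\mathcal B_m(A)$. By universality, $p_n(a,b)$ converges strongly to a projection for every pair of self-adjoint contractions $a,b$.

Write $\bar t=\max(-1,\min(t,1))$ and define
$$\Gamma(a,b,c)=\lim_n|c|^{1/2}p_n(\bar a,\bar b)\,|c|^{1/2}.$$
Then $0\le\Gamma(a,b,c)\le|c|$. Since $\mathcal B_m(A)$ is a C\*-algebra, every order-generated operation sends $(a_0,b_0,1)$ into $\mathcal B_m(A)$. But $\Gamma(a_0,b_0,1)=\hat x$. ∎

**Proof of Corollary B.** Suppose $\rho$ is a faithful representation of $\mathcal B_m(A)$ with strongly sequentially closed range. Being an order isomorphism onto its range, $\rho$ preserves limits of bounded monotone sequences. So it agrees on $\mathcal B_m(A)$ with the normal extension $\bar\rho$ of $\rho|_A$. For the element $\hat x$ of Case I, there is therefore $b\in\mathcal B_m(A)$ with $\bar\rho(\hat x-b)=0$.

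The support of a pure state is a closed minimal projection. It lies in $\mathcal B_m(A)$, so $\bar\rho$ does not annihilate it. Hence every pure state vanishes on $\ker\bar\rho$, and in particular on $\hat x-b$. Choquet's theorem and the barycentric formula give $\hat x=b$, a contradiction. ∎

**Proof of Corollary C.** The inclusions are clear. In each case put $S=\{\pi\in\widehat A:\pi(\hat x)\neq0\}$, and let $(a_k)$ be dense in the unit ball of $A$.

The central support of $\hat x$ is the range projection of $\sum_k2^{-k}a_k\hat x^2a_k^*$. Hence $S\in\mathcal D_s$ in Case I and $S\in\mathcal D_w$ in Case II. In Case III, $S\in\mathcal M$, because $\pi_\varphi\in S$ exactly when $\varphi(a_k^*\hat xa_k)\ne0$ for some $k$.

Suppose $S$ were defined by a central projection $p\in\mathcal B(A)$, and put $b=\Phi(p)\in\mathcal B(F)$. Let $\varphi$ be a pure state of $F$. Since $F^{**}$ is a corner of $A^{**}$, the state $\varphi\circ\Phi$ is pure, and its representation annihilates $\hat x$ exactly when $\varphi\in\mathcal P_0$. So $\varphi(b)=0$ for $\varphi\in\mathcal P_0$, and $\varphi(b)=1$ for every other pure state. This contradicts Proposition 10. ∎
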